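# Loop lemmata for ω-categorical and promise constraint satisfaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every ω-categorical structure that does not pp-construct all finite structures has a 4-ary pseudo-Siggers polymorphism and a pseudo-Olšák polymorphism. We also reduce 4-to-1 games to the approximate colouring of digraphs that map to any fixed smooth digraph of algebraic length 1. Together with the recent 4-to-1 Games Theorem, this proves the Brakensiek–Guruswami conjecture on promise graph homomorphism. It also extends the hardness part of the Barto–Kozik–Niven loop lemma to all ω-categorical digraphs. Finally, we prove the full algebraic pseudo-loop lemma for every extremely amenable oligomorphic group.

## 1. Introduction

A digraph is *smooth* if every vertex has an in-neighbour and an out-neighbour. It has *algebraic length 1* if some closed oriented walk has exactly one more forward step than backward steps. A structure is *omni-expressive* if it pp-constructs every finite structure.

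Barto, Kozik and Niven [BKN] proved that a finite smooth digraph of algebraic length 1 has a loop or is omni-expressive. We study two long-sought extensions of this theorem.

### ω-categorical structures

Here loops are replaced by *pseudo-loops*, which are edges inside an orbit of an oligomorphic group. The corresponding identities involve unary polymorphisms $u,v,u_i$:

- **6-ary pseudo-Siggers:** $u\,s(x,y,x,z,y,z)=v\,s(y,x,z,x,z,y)$.
- **4-ary pseudo-Siggers:** $u\,t(a,r,e,a)=v\,t(r,a,r,e)$.
- **Pseudo-Olšák:** $u_1o(x,x,y,y,y,x)=u_2o(x,y,x,y,x,y)=u_3o(y,x,x,x,y,y)$.

Barto and Pinsker [BP] proved a pseudo-loop lemma for graphs containing a triangle. They deduced that every ω-categorical structure that is not omni-expressive satisfies the first identity. The lemma was extended to non-bipartite graphs in [BBKMP].

Whether the other two identities follow has been open; see [Bod, Question 22] and [BKNP, BPS]. Brunar, Kozik, Nagy and Pinsker [BKNP] obtained the 4-ary identity when all unions of two orbits are relations of the structure. Brunar, Pinsker and Schöbi [BPS] obtained both identities for temporal and phylogeny languages, using the classifications of these languages. Mottet [Mot] showed that failure of the pseudo-Olšák identities implies NP-hardness. We settle both questions.

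**Theorem A.**

1. *Every ω-categorical structure that is not omni-expressive has a 4-ary pseudo-Siggers polymorphism and a pseudo-Olšák polymorphism.*
2. *For ω-categorical model-complete cores, the three conditions above are equivalent.*
3. *Let $V$ be a countable digraph in which some vertex lies on closed walks of lengths 2 and 3. Let $G\le \mathrm{Aut}(V)$ be oligomorphic. Then $V$ has a pseudo-loop modulo $G$, or its expansion by the $G$-orbits of vertices is omni-expressive.*

### Promise problems

Brakensiek and Guruswami [BG] conjectured that for finite loopless non-bipartite graphs $H\to H'$, it is NP-hard to distinguish graphs that map to $H$ from graphs that do not map to $H'$.

The conjecture is known when $H'$ is 4-colourable [AFOTW]. When $H$ contains a triangle, it follows from the 4-to-1 Games Theorem of Fei, Minzer and Wang [FMW] through [DMR, GS, KOWŽ]. To my knowledge, the general case was known only under the stronger Rich 2-to-1 Conjecture [BBN].

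**Theorem B.** *Let $V$ be a finite or ω-categorical digraph containing a smooth subdigraph of algebraic length 1. For every $m$, it is NP-hard to distinguish finite digraphs that map to $V$ from finite digraphs that are not $m$-colourable.*

**Corollary.**

1. *The Brakensiek–Guruswami conjecture holds.*
2. *Every ω-categorical smooth digraph of algebraic length 1 has an NP-hard CSP or has infinite chromatic number. In the latter case it has a pseudo-loop modulo every oligomorphic group.*
3. *Let $R$ be a finite relation invariant under cyclic shifts. Suppose some tuple can be turned into its cyclic shift inside $R$ by changing one entry at a time. Then for every $m$ it is NP-hard to distinguish satisfiable instances of $\mathrm{CSP}(R)$ from instances in which every $m$-colouring of the variables makes some constraint monochromatic.*

Item 2 was known for the list version of the CSP [BKNP]. Here neither lists nor constants are needed. Hardness as in item 3 was known for symmetric reconfigurable relations under the Rich 2-to-1 Conjecture [BBN].

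Combining the methods of the two proofs gives an algebraic statement for all smooth digraphs.

**Theorem C.** *Let $\mathbb A$ be countable and let $G\le\mathrm{Aut}(\mathbb A)$ be oligomorphic and extremely amenable. Suppose that $\mathbb A$, expanded by all $G$-orbits of tuples, is not omni-expressive. Let $V$ be a smooth digraph pp-interpretable in $\mathbb A$ such that $V/G$ has algebraic length 1. Then $V$ has a pseudo-loop modulo $G$.*

This extends the temporal digraph theorem of [BPS] from $(\mathbb Q;<)$ to every ω-categorical Ramsey structure, and it uses no classification.

**Scope.** Theorem B and its corollary use the main theorem of the preprint [FMW]. Theorems A and C do not. I do not prove Theorem C for arbitrary oligomorphic groups, and I do not address pseudo-WNU polymorphisms.

## 2. Notation and cited results

**Digraphs.** Walks are directed unless called oriented. We write $H\to V$ if there is a homomorphism. The chromatic number is $\chi$; it is infinite if there is a loop. Call a digraph *aperiodic* if some vertex lies on closed walks of two coprime lengths, and hence on closed walks of all large lengths.

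The vertices of $L^kH$ are the walks $(x_0,\dots,x_k)$ in $H$. Each walk of length $k+1$ gives an edge $(x_0,\dots,x_k)\to(x_1,\dots,x_{k+1})$. The construction respects homomorphisms and products, and $L^{k+1}H=L(L^kH)$.

Given a proper colouring of $LH$, colour each vertex of $H$ by the set of colours of its incoming edges. This is a proper colouring of $H$. Thus, with $\mathrm{tow}_0(m)=m$ and $\mathrm{tow}_{k+1}(m)=2^{\mathrm{tow}_k(m)}$, we have the classical bound

$$\chi(L^kH)\le m\ \Longrightarrow\ \chi(H)\le \mathrm{tow}_k(m).\tag{1}$$

**Operations.** For $f:A^X\to A$ and $\pi:X\to X'$, define the minor $f^\pi(x)=f(x\circ\pi)$. In an ω-categorical structure $\mathbb A$, write $f\equiv g$ if on every finite set of inputs $g=\alpha f$ for some automorphism $\alpha$.

For a finite digraph $D$, a *$D$-operation* is a polymorphism $w$, with arguments indexed by the edges of $D$, such that $w^{\rm src}\equiv w^{\rm tgt}$. Here src and tgt send an edge to its source and target.

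We use the following results.

**(F1)** [Bod]. Every ω-categorical structure is homomorphically equivalent to a finite or ω-categorical model-complete core, called a *core* below. Polymorphisms of a core preserve all orbits of tuples.

**(F2)** [BP]. A core has a 6-ary pseudo-Siggers polymorphism if and only if no stabiliser of finitely many points in its polymorphism clone has a clone homomorphism to the projections. This holds whenever the core is not omni-expressive.

**(F3)** Compactness; see [BP, Lemma 4.2], [GJP] and [Bod, Chapter 10]. Suppose that for every finite $F\subseteq A$ there is a polymorphism $w$ such that $w^{\rm src}$ and $w^{\rm tgt}$ agree on inputs from $F$ up to an automorphism. Then a $D$-operation exists. Moreover, if $f_1\equiv\dots\equiv f_n$, then $u_1f_1=\dots=u_nf_n$ for some endomorphisms $u_i$.

**(F4)** Canonisation [BoP]. Let an extremely amenable group $G$ act continuously on a countable set $X$, and let $G'$ be oligomorphic on $X'$. For any $f:X\to X'$, the pointwise closure of $G'fG$ contains a map that sends tuples in a common $G$-orbit to tuples in a common $G'$-orbit.

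**(F5)** Haight's theorem [Hai], in the form of [AHLNVW, §4]. For every $h\ge1$ there are $q$ and $X\subseteq\mathbb Z_q$ with $X-X=\mathbb Z_q$ and $0\notin hX$. Here $hX$ is the $h$-fold sumset.

For $f:Q^n\to[0,1]$, let $f=\sum_S f_S$ be its orthogonal (Efron–Stein) decomposition under the uniform measure. Put
$$I_i^{\le\nu}(f)=\sum_{S\ni i,\ |S|\le\nu}\|f_S\|_2^2 .$$
Then $\sum_i I_i^{\le \nu}(f)\le\nu$.

**(F6)** A direct consequence of [DMR, Theorem 3.1]. Let $P$ be a symmetric, irreducible, aperiodic Markov operator on a finite set $Q$, and let $\varepsilon>0$. There are $\delta>0$ and $\nu$, independent of $n$, with the following property. If $f,g:Q^n\to[0,1]$ have means at least $\varepsilon$ and $\langle f,P^{\otimes n}g\rangle=0$, then some $i$ satisfies both $I_i^{\le\nu}(f)\ge\delta$ and $I_i^{\le\nu}(g)\ge\delta$.

A *$d$-to-1 game* is a bipartite multigraph with sides $U,W$, possibly with edge weights. Each edge $e$ carries a map $p_e:\Sigma_U\to\Sigma_W$ with fibres of size at most $d$. A labelling $\lambda$ satisfies $e=(u,w)$ if $p_e(\lambda(u))=\lambda(w)$. The *value* is the largest fraction of the edge weight satisfied by a labelling.

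**(F7)** [FMW]. For every $\varepsilon>0$ there is a bound on the alphabet sizes for which it is NP-hard to distinguish 4-to-1 games of value 1 from those of value at most $\varepsilon$.

Any fixed $d$ in place of 4 would suffice. The case $d=2$ is announced in [OAI].

## 3. Two lemmata on walks

The first lemma is a version of the marker method from symbolic dynamics.

**Lemma 1.** *Let $g\ge 1$, and let $H$ be a finite digraph with no closed walk of length $1,\dots,g$. There is $k=k(H,g)$ with the following property. Let $Z\to H$, let $V$ be a digraph, and let $a:Z\to V$ be a map. Suppose that whenever $Z$ has a walk of length $j$ from $z$ to $z'$, with $g<j\le2g+1$, the digraph $V$ has a walk of length $j$ from $a(z)$ to $a(z')$. Then $L^kZ\to V$.*

*Proof.* Fix a homomorphism $\eta:Z\to H$ and list the vertices of $H$ as $h_1,\dots,h_n$. Given a finite walk $(z_i)$ in $Z$, mark positions in $n$ rounds. In round $p$, mark every $i$ with $\eta(z_i)=h_p$ that is at distance more than $g$ from all marks of earlier rounds.

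Marks of the same round are also more than $g$ apart, by the assumption on $H$. Every position is within distance $g$ of a mark. Hence consecutive marks are at a distance in $(g,2g+1]$. Whether $i$ is marked depends only on the part of the walk within distance $ng$ of $i$.

For each triple $(z,z',j)$ as in the statement, fix a walk $W(z,z',j)$ of length $j$ from $a(z)$ to $a(z')$. Put $b=ng+2g+2$ and $k=2b$. Given a walk $(z_{-b},\dots,z_b)$, let $i\le0<i'$ be the consecutive marks around $0$. They lie in $[-2g,2g+1]$. Send the walk to the vertex reached after $-i$ steps along $W(z_i,z_{i'},i'-i)$.

The two windows of a walk $(z_{-b},\dots,z_{b+1})$ have the same marks in $[-2g,2g+2]$. They are therefore sent to consecutive vertices of $W(z_i,z_{i'},i'-i)$. ∎

Taking $Z=H$ and $a$ constant gives two consequences.

- **(M1)** If a vertex of $D$ lies on closed walks of lengths 2 and 3, then $L^kK_3\to D$ for some $k$.
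- **(M2)** If $D$ is aperiodic, there is $g$ such that every finite $H$ without closed walks of length $1,\dots,g$ satisfies $L^kH\to D$ for some $k$.

The next lemma reduces smooth digraphs, which may even be acyclic, to finite aperiodic ones. It is not needed for Theorem A.

**Lemma 2.** *Let $V$ be a finite or ω-categorical digraph containing a smooth subdigraph of algebraic length 1. For every $m$ there are a finite aperiodic digraph $D$ and a finite digraph $S$ with $\chi(S)>m$ and $D\times S\to V$.*

*Proof.* The edge relation $E$ has only finitely many distinct relational powers. Hence $E^N=E^{2N}$ for some $N\ge2$. For $j\ge N$, the relation $E^j$ then depends only on $j \bmod N$.

Let $B_\ell$ consist of directed cycles of lengths $\ell$ and $\ell+1$ sharing one vertex. Let $k=k(B_{N+1},N)$ be given by Lemma 1. Take $n>\mathrm{tow}_k(m)$, let $T_n$ be the transitive tournament on $\{1,\dots,n\}$, and put $S=L^kT_n$. By (1), $\chi(S)>m$.

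Define a digraph $Q$ on the bi-infinite walks $w:\mathbb Z\to V$ by
$$w\to w'\iff \big(w(2Ni),\,w'(2Ni')\big)\in E^{N+1}\quad\text{for all }1\le i<i'\le n.$$
Thus $(w,i)\mapsto w(2Ni)$ is a homomorphism $Q\times T_n\to(V,E^{N+1})$. We show that $Q$ is aperiodic. Write $\sigma^tw=w(\cdot+t)$. All congruences below are modulo $N$.

(i) We have $w\to\sigma w$ and $w\to\sigma^{1-N}w$, since the relevant subwalks of $w$ have lengths that exceed $N$ and are congruent to $1$. So $w$ lies on a closed walk of length $N$ in $Q$. Also, for every $t\in\mathbb Z$, there is a walk from $w$ to $\sigma^tw$ of length congruent to $t$.

(ii) Suppose $w(0)=w'(0)$. Following $w$ until time $0$ and $w'$ afterwards shows that $\sigma^{-2N(n+1)}w\to\sigma w'$. By (i), $Q$ has a walk from $w$ to $w'$ of length congruent to $0$.

Let $v_0,\dots,v_h=v_0$ be a closed oriented walk of algebraic length 1 in the smooth subdigraph, with step signs $\epsilon_j=\pm1$. By smoothness there are bi-infinite walks $w_j$ with $w_j(0)=v_j$ and $w_h=w_0$. There are also bi-infinite walks $u_j$ with $u_j(0)=v_{j-1}$ and $u_j(\epsilon_j)=v_j$.

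Passing through $u_j$ and $\sigma^{\epsilon_j}u_j$, facts (i) and (ii) give a walk in $Q$ from $w_{j-1}$ to $w_j$ of length congruent to $\epsilon_j$. So $w_0$ lies on a closed walk of length congruent to $1$, and on one of length $N$. Hence $Q$ is aperiodic.

For large $\ell$, the digraph $B_\ell$ therefore maps to both $Q$ and $B_{N+1}$. Then $Z=B_\ell\times T_n$ maps to $B_{N+1}$ and has a homomorphism $a$ to $(V,E^{N+1})$. Since $E^{j(N+1)}=E^j$ for $j>N$, Lemma 1 gives
$$L^kB_\ell\times S=L^kZ\to V.$$
Finally, $D=L^kB_\ell$ is aperiodic, because any fixed walk in $B_\ell$ extends to closed walks of all large lengths. ∎

## 4. Proof of Theorem A

The idea is to weaken the Siggers identity to two inequalities. These survive a passage to subsets, which undoes one application of $L$.

A *Siggers system* consists of a digraph $V$, a 6-ary polymorphism $s$, a ternary polymorphism $r$, and a map $\rho$ from $V$ to a finite poset $P$, such that:

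- **(S1)** If $x\to y$, then $\rho(y)\not\le\rho(x)$.
- **(S2)** For each $c\in P$, the set $\{x:\rho(x)\ge c\}$ is closed under $s$ and $r$.
- **(S3)** For all $x,y,z$, the value $\rho(r(x,y,z))$ is at most both $\rho(s(x,y,x,z,y,z))$ and $\rho(s(y,x,z,x,z,y))$.

The next proof uses descent to neighbourhoods, an idea from [BP].

**Lemma 3.** *$K_3$ does not map to the digraph of a Siggers system.*

*Proof.* Suppose it does. Among the sets $B\subseteq V$ that are closed under $s$ and $r$ and contain a symmetric triangle, choose one with $|\rho(B)|$ minimal. Let $x,y,z$ be a triangle in $B$. Put $c=\rho(r(x,y,z))$, so that $c\in\rho(B)$, and define
$$B'=\{v\in B:\ u\to v\text{ for some }u\in V\text{ with }\rho(u)\ge c\}.$$
By (S2), $B'$ is closed under $s$ and $r$. By (S1), $c\notin\rho(B')$.

The elements
$$a_0=s(x,y,x,z,y,z),\quad a_1=s(y,z,y,x,z,x),\quad a_2=s(z,x,z,y,x,y)$$
form a symmetric triangle in $B$, since their arguments are pairwise distinct in every position. For the same reason, $b=s(y,x,z,x,z,y)$ satisfies $b\to a_0$.

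By (S3), $\rho(b)\ge c$ and $\rho(a_0)\ge c$. The first inequality puts $a_0$ in $B'$, and the second puts $a_1$ and $a_2$ in $B'$. This contradicts minimality. ∎

**Lemma 4.** *If $LH$ maps to a Siggers system, then $H$ maps to a Siggers system.*

*Proof.* Let $f:LH\to V$ be a homomorphism to a Siggers system. Let $V'$ be the power set of $V$, with
$$I\to J\iff\text{there is }y\in J\text{ such that }x\to y\text{ for all }x\in I.$$
The map $v\mapsto\{f(u,v):u\to v\}$ is a homomorphism $H\to V'$. Indeed, an edge $v\to v'$ is witnessed by $y=f(v,v')$.

Let $s$ and $r$ act on sets elementwise, so that $s(I_1,\dots,I_6)=\{s(x_1,\dots,x_6):x_i\in I_i\}$. If $y_i$ witnesses $I_i\to J_i$ for each $i$, then $s(y_1,\dots,y_6)$ witnesses $s(I_1,\dots,I_6)\to s(J_1,\dots,J_6)$. So $s$ is a polymorphism of $V'$, and likewise $r$.

Define
$$\rho'(I)=\{c\in P:\ c\le\rho(x)\text{ for some }x\in I\},$$
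and order the subsets of $P$ by inclusion. We check the axioms.

(S1) If $y$ witnesses $I\to J$, then $\rho(y)\in\rho'(J)\setminus\rho'(I)$.

(S2) If $c\in\rho'(I_i)$ for all $i$, pick $x_i\in I_i$ with $\rho(x_i)\ge c$. Then $\rho(s(x_1,\dots,x_6))\ge c$, so $c\in\rho'(s(I_1,\dots,I_6))$. The same holds for $r$.

(S3) Let $c\le\rho(r(x,y,z))$ with $x\in I$, $y\in J$, $z\in K$. Then $c\le\rho(s(x,y,x,z,y,z))$, so $c\in\rho'(s(I,J,I,K,J,K))$. The other inequality is proved in the same way. ∎

The digraph $V'$ is a form of the right adjoint of $L$, which was used for promise problems in [KOWŽ]. Iterated line digraphs were used for ordinary loop conditions by Olšák [Olš].

**Proposition 5.** *Let $s$ be a 6-ary polymorphism of a digraph $V$. Suppose $V$ is partitioned into finitely many classes closed under $s$, and that $s(x,y,x,z,y,z)$ and $s(y,x,z,x,z,y)$ always lie in the same class. If $L^kK_3\to V$ for some $k$, then some class contains an edge.*

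*Proof.* Suppose no class contains an edge. Let $\rho(x)$ be the class of $x$, order the classes by equality, and put $r(x,y,z)=s(x,y,x,z,y,z)$. This is a Siggers system. Applying Lemma 4 $k$ times contradicts Lemma 3. ∎

**Proposition 6.** *Let $\mathbb A$ be a core with a 6-ary pseudo-Siggers polymorphism $s$. Let $D$ be a finite digraph with $L^kK_3\to D$ for some $k$. Then $\mathbb A$ has a $D$-operation.*

*Proof.* Fix a finite $F\subseteq A$. Let $V$ be the set of maps $F^{D}\to A$, where $D$ also denotes the vertex set. Thus $V$ is a finite power of $A$. Its edges are the pairs of restrictions of $(w^{\rm src},w^{\rm tgt})$, where $w$ ranges over the polymorphisms with arguments indexed by the edges of $D$.

The projections give a homomorphism $D\to V$. Acting coordinatewise, $s$ is a polymorphism of $V$. By (F1), the partition of $V$ into orbits satisfies the hypotheses of Proposition 5. So some edge lies inside an orbit. Since $F$ was arbitrary, (F3) gives a $D$-operation. ∎

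*Proof of Theorem A.* First let $\mathbb A$ be a core with a 6-ary pseudo-Siggers polymorphism. In the digraph with edges $(a,r),(r,a),(e,r),(a,e)$, the vertex $a$ lies on closed walks of lengths 2 and 3. By (M1) and Proposition 6, there is a polymorphism $t$ with $t(a,r,e,a)\equiv t(r,a,r,e)$.

For any such $t$, substituting $(x,y,y)$ and $(y,x,y)$ for $(a,r,e)$ gives
$$t(x,y,y,x)\equiv t(y,x,y,y)\equiv t(x,y,x,y).$$
So $o(x_1,\dots,x_6)=t(x_2,x_5,x_4,x_6)$ satisfies the Olšák identities up to $\equiv$. In both cases (F3) supplies the unary maps.

Conversely, let $o,u_1,u_2,u_3$ satisfy the pseudo-Olšák identities in a core, and let $\bar c$ be a finite tuple. The tuple $u_io(\bar c,\dots,\bar c)$ does not depend on $i$. By (F1) there are automorphisms $\alpha,\beta$ such that $\alpha o$ and all the maps $\beta u_i\alpha^{-1}$ fix $\bar c$. These operations again satisfy the identities, which projections do not. By (F2) the core has a 6-ary pseudo-Siggers polymorphism. This proves item 2.

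For item 1, let $\mathbb C$ be the core of $\mathbb A$, with homomorphisms $h:\mathbb A\to\mathbb C$ and $\iota:\mathbb C\to\mathbb A$. The core is not omni-expressive, so it satisfies all three conditions by (F2) and item 2.

Suppose a polymorphism $w$ of $\mathbb C$ satisfies $w^{\pi_1}\equiv\dots\equiv w^{\pi_n}$. Then so does $h\iota w$. By (F3) there are endomorphisms $u_j$ of $\mathbb C$ such that all the maps $u_jh\iota w^{\pi_j}$ coincide. The polymorphism $\iota w(h(\cdot),\dots,h(\cdot))$ and the endomorphisms $\iota u_jh$ then satisfy the corresponding identities in $\mathbb A$. So $\mathbb A$ satisfies all three conditions.

For item 3, suppose the expansion is not omni-expressive. It then has a 6-ary pseudo-Siggers polymorphism, and all the operations involved preserve the orbits of vertices. Apply (M1) and Proposition 5. ∎

## 5. Long codes without short cycles

The reductions in [DMR, GS] use long codes over a large clique. We replace the clique by a Cayley digraph that is rich enough for their analysis but has no short directed cycles, so that (M2) applies to it.

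For $Y\subseteq\mathbb Z_q$, let $H_Y$ be the digraph on $\mathbb Z_q$ with $x\to y$ if and only if $y-x\in Y$. Call $Y$ *$d$-rich* if every subset of $\mathbb Z_q$ of size at most $3d^2$ has a translate inside $Y$. The following argument is adapted from [AHLNVW].

**Lemma 7.** *For all $d,g\ge1$ there is a $d$-rich set $Y$ such that $H_Y$ has no closed walk of length $1,\dots,g$.*

*Proof.* Choose $b$ with $2^b\ge3d^2$. By (F5), take $X\subseteq\mathbb Z_q$ with $X-X=\mathbb Z_q$ and $0\notin(b\cdot g!)X$. Put $Y=bX$. If $0\in jY$ with $1\le j\le g$, then $0\in(g!)Y$, which is false. So $H_Y$ has no such closed walk.

We show by induction on $i$ that every set of size at most $2^i$ lies in a translate of $iX$. This is clear for $i=0$, where $0X=\{0\}$. For the step, split the set into two halves, contained in $\gamma_1+iX$ and $\gamma_2+iX$. Write $\gamma_1-\gamma_2=x_1-x_2$ with $x_1,x_2\in X$. Both halves then lie in $(\gamma_1-x_1)+(i+1)X$. The case $i=b$ shows that $Y$ is $d$-rich. ∎

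A *$d$-system* $\Phi$ consists of a finite set $U$, finite sets $\Omega_u$ for $u\in U$, and constraints $(u,u',p,p')$. In a constraint, $p:\Omega_u\to\Lambda$ and $p':\Omega_{u'}\to\Lambda$ are maps to a common finite set, with fibres of size at most $d$. We allow $u=u'$.

The digraph $\Gamma(\Phi,Y)$ has vertices $(u,x)$ with $u\in U$ and $x\in\mathbb Z_q^{\Omega_u}$. There is an edge $(u,x)\to(u',x')$ if some constraint $(u,u',p,p')$ satisfies
$$x'(b)-x(a)\in Y\quad\text{whenever }p(a)=p'(b).\tag{2}$$

**Lemma 8.** *Let $Y\subseteq\mathbb Z_q$ be $d$-rich, with $q\ge2$, and let $M\ge1$. There is $K=K(d,Y,M)$ with the following property. For every $d$-system with $\chi(\Gamma(\Phi,Y))\le M$, there are a map $c:U\to\{1,\dots,M\}$ and sets $J_u\subseteq\Omega_u$ of size at most $K$ such that*
$$p(J_u)\cap p'(J_{u'})\ne\varnothing$$
*for every constraint $(u,u',p,p')$ with $c(u)=c(u')$.*

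*Proof.* For $z\in\mathbb Z_q^d$, use richness to choose $\gamma(z)$ with
$$\gamma(z)+z_j-z_i+e\in Y\qquad\text{for all } i,j\le d\text{ and } e\in\{-1,0,1\}.$$
Make the choice depend only on the differences $z_j-z_i$. Then $\theta(z)=z+(\gamma(z),\dots,\gamma(z))$ is a permutation of $\mathbb Z_q^d$, since it acts as a translation on each coset of the diagonal.

Let $P$ be the Markov operator on $\mathbb Z_q^d$ that adds a uniformly random vector from $\{-1,0,1\}^d$. It is symmetric, irreducible and aperiodic. If $z'$ is reachable from $\theta(z)$ in one step, then
$$z'_j-z_i\in Y\quad\text{for all }i,j.\tag{3}$$
Take $\delta,\nu$ from (F6) for $P$ and $\varepsilon=1/M$.

Fix a proper $M$-colouring. Let $c(u)$ be a most frequent colour among the vertices $(u,x)$, and let $f_u:\mathbb Z_q^{\Omega_u}\to\{0,1\}$ be the indicator of that colour. Its mean is at least $1/M$. Put
$$J_u=\{a\in\Omega_u: I_a^{\le d\nu}(f_u)\ge\delta/d\}.$$
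Then $|J_u|\le K:=\lceil d^2\nu/\delta\rceil$.

Consider a constraint with $c(u)=c(u')$. Pad every fibre of $p$ and $p'$ to size $d$ with dummy coordinates, and order each fibre. This turns $f_u$ and $f_{u'}$ into functions $f$ and $f'$ on $(\mathbb Z_q^d)^\Lambda$. Apply $\theta$ to each block separately. By (2), (3) and properness of the colouring,
$$\langle f\circ\theta^{-1},P^{\otimes\Lambda}f'\rangle=0.$$

Permuting the alphabet does not change low-degree influences. So (F6) gives $\lambda\in\Lambda$ with $I_\lambda^{\le\nu}(f)\ge\delta$ and $I_\lambda^{\le\nu}(f')\ge\delta$.

The component of $f$ indexed by $T\subseteq\Lambda$ is the sum of the components $(f_u)_S$ with $p(S)=T$. These sets satisfy $|S|\le d|T|$. Therefore
$$\delta\le I_\lambda^{\le\nu}(f)\le\sum_{a\in p^{-1}(\lambda)}I_a^{\le d\nu}(f_u).$$
The sum has at most $d$ terms, so $\lambda\in p(J_u)$. In the same way, $\lambda\in p'(J_{u'})$. ∎

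## 6. Proof of Theorem B and its corollary

Given $V$ and $m$, choose constants in the following order.

1. Take $D$ and $S$ from Lemma 2.
2. By (M2) and Lemma 7, take a 4-rich set $Y$ and an integer $k$ with $L^kH_Y\to D$.
3. Put $M=\mathrm{tow}_k(m^{|S|})$, and take $K=K(4,Y,M)$ from Lemma 8.
4. Take $0<\varepsilon<1/(MK^2)$.

Consider a 4-to-1 game as in (F7). Define a 4-system $\Phi$ on its left side $U$, with $\Omega_u=\Sigma_U$. It has a constraint $(u,u',p_e,p_{e'})$ for each ordered pair of edges $e=(u,w)$ and $e'=(u',w)$, including $e=e'$. Put $\Gamma=\Gamma(\Phi,Y)$ and output
$$I=L^k\Gamma\times S.$$
This takes polynomial time, since $q$, $k$, $S$ and the alphabet sizes are bounded by constants.

**Completeness.** If $\lambda$ satisfies every edge of the game, then $(u,x)\mapsto x(\lambda(u))$ is a homomorphism $\Gamma\to H_Y$ by (2). Hence
$$I\to L^kH_Y\times S\to D\times S\to V.$$

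**Soundness.** Let $\varphi$ be a proper $m$-colouring of $I$. Colour each vertex $v$ of $L^k\Gamma$ by the function $\varphi(v,\cdot)$. If two adjacent vertices received the same function, that function would be a proper $m$-colouring of $S$. So $\chi(L^k\Gamma)\le m^{|S|}$, and (1) gives $\chi(\Gamma)\le M$.

Take $c$ and the sets $J_u$ from Lemma 8. We may ignore isolated vertices of the game. The constraints with $e=e'$ show that every $J_u$ is nonempty.

For each $w\in W$, group the edges $(u,w)$ according to $c(u)$. Choose a group carrying at least $1/M$ of their weight, and an edge $e_0=(u_0,w)$ in that group. Label $w$ by the image under $p_{e_0}$ of a random element of $J_{u_0}$. Independently, label each $u$ by a random element of $J_u$.

By Lemma 8, each edge in a chosen group is satisfied with probability at least $1/K^2$. So the game has value at least $1/(MK^2)>\varepsilon$. By (F7), this proves Theorem B. ∎

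*Proof of the corollary.* For item 1, an undirected odd cycle is smooth and has algebraic length 1. Apply Theorem B with $V=H$ and $m=\chi(H')$, and forget the orientations of the output.

For item 2, if $\chi(V)$ is finite, apply Theorem B with $m=\chi(V)$. If $\chi(V)$ is infinite, every partition into finitely many orbits has an edge inside a class.

For item 3, let $n$ be the arity of $R$, and let $\sigma$ be the left cyclic shift. Define a digraph $V$ on $R$ by
$$a\to a'\iff (a_2,\dots,a_n)=(a'_1,\dots,a'_{n-1}).$$
Always $a\to\sigma a$. If $a,a'\in R$ differ only in entry $i$, then
$$a\to\dots\to\sigma^{i-1}a\to\sigma^ia'\to\dots\to\sigma^na'=a'$$
is a walk of length $n$. So the given tuple lies on closed walks of length $n$ and of a length congruent to $-1$ modulo $n$. These form a smooth subdigraph of algebraic length 1.

Given a digraph $I$, create an $R$-constraint on $n$ new variables for each vertex. Along each edge, identify the last $n-1$ variables of the source with the first $n-1$ variables of the target. If $I\to V$, this instance is satisfiable.

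Conversely, suppose the variables are $m$-coloured with no monochromatic constraint. Adjacent vertices of $I$ then have different tuples of colours, since equal tuples would be constant. So $\chi(I)\le m^n$, and Theorem B applies. ∎

## 7. Proof of Theorem C

Add all $G$-orbits to $\mathbb A$ and replace $G$ by its closure. Now $\mathbb A$ is a core with automorphism group $G$. By (F2), it has a 6-ary pseudo-Siggers polymorphism.

### Step 1. The digraph $V$ has algebraic length 1

Lifting a closed oriented walk from $V/G$ gives an oriented walk of algebraic length 1 between two vertices $v,v'$ of the same orbit.

Suppose $V$ does not have algebraic length 1. The algebraic lengths of closed oriented walks in the weak component of $v$ then form a proper subgroup of $\mathbb Z$. So this component maps to a directed cycle $\mathbb Z_n$ with $n\ge2$, and so does each of its $G$-translates. Fixing such maps gives a finite colouring of the orbit of $v$.

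By (F4) with $G'$ trivial, there is $\alpha\in G$ such that $\alpha v$ and $\alpha v'$ have the same colour. But their colours differ by 1, a contradiction.

### Step 2. Reduction to aperiodic digraphs

Passing to the preimage under the interpretation, we may assume that $V$ is pp-definable on a power of $A$. Apply Lemma 2 with $m$ the number of orbits of vertices of $V$.

Define $V^S$ on the maps $S\to V$, with $f\to f'$ if $f(s)\to f'(s')$ for all edges $s\to s'$ of $S$. This digraph is pp-definable, and $D\to V^S$.

Suppose $f\to f'$ is a pseudo-loop of $V^S$. Since $\chi(S)>m$, some edge $s\to s'$ has $f(s)$ and $f(s')$ in one orbit. Then $f(s)\to f'(s')$ is a pseudo-loop of $V$. Replacing $V$ by $V^S$, we may therefore assume that $V$ is aperiodic.

Suppose for a contradiction that $V$ has $m$ orbits and no pseudo-loop. By (M2) and Lemma 7, there are a 2-rich set $Y$, an integer $k$ and a homomorphism $\varphi:L^kH_Y\to V$. Put $M=\mathrm{tow}_k(m)$ and $\ell=K(2,Y,M)$.

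### Step 3. A long code of large chromatic number

Let $C$ be the set of the six directed edges of $K_3$. Define a 2-system $\Phi$ with one index $u$, with $\Omega_u=C^\ell$, and with one constraint for each $j\le\ell$. In constraint $j$, the map $p$ replaces the $j$-th entry by its target, and $p'$ replaces it by its source. Both maps keep the other entries.

If $p(a)=p'(b)$ in constraint $j$, then $a$ and $b$ differ in exactly the $j$-th entry. A set containing such a pair for every $j$ has more than $\ell$ elements. Indeed, choosing one pair for each $j$ gives a forest with $\ell$ edges, because a cycle would change some entry exactly once.

By Lemma 8, the digraph $\Gamma=\Gamma(\Phi,Y)$ therefore satisfies $\chi(\Gamma)>M$. We will reach a contradiction with (1) by properly colouring $L^k\Gamma$ with $m$ colours.

### Step 4. An operation with $\ell$ separate symmetries

Let $W$ be the set of walks in $K_3$ with $k+2$ edges, written $(e_0,\dots,e_{k+1})$. Let $\pi$ delete the last edge and let $\pi'$ delete the first. Proposition 6, applied to $L^{k+1}K_3$, gives a polymorphism $w:A^W\to A$ with $w^\pi\equiv w^{\pi'}$.

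This property passes to the closure of $GwG$, where $G$ acts diagonally on $A^W$. By (F4), we may assume that $w$ sends tuples in a common orbit of this action to tuples in a common orbit.

Define polymorphisms $w_i:A^{W^i}\to A$ by $w_1=w$ and
$$w_{i+1}(x)=w\big((w_i(x(\cdot,\omega)))_{\omega\in W}\big).$$
Let $\pi_j$ and $\pi'_j$ apply $\pi$ and $\pi'$, respectively, to the $j$-th entry only. Then
$$w_i^{\pi_j}\equiv w_i^{\pi'_j}\qquad\text{for all }j\le i.\tag{4}$$
For $j=i$, this is a substitution instance of $w^\pi\equiv w^{\pi'}$. For $j<i$, it follows by induction on $i$ from the orbit property of $w$.

### Step 5. The colouring

Label each edge of $\Gamma$ by a constraint $j$ that witnesses it. Consider a walk $x_0\to\dots\to x_n$ in $\Gamma$, with $n\le k+1$ and labels $j_1,\dots,j_n$. Let $\omega\in W^\ell$ have $j$-th entry $(e_{j,0},\dots,e_{j,k+1})$. Define $a_0,\dots,a_n\in C^\ell$ by
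$$(a_i)_j=e_{j,n(i,j)},\qquad n(i,j)=|\{h\le i:j_h=j\}|.$$
Then $p(a_{i-1})=p'(a_i)$ in constraint $j_i$. By (2), the sequence $(x_0(a_0),\dots,x_n(a_n))$ is a walk in $H_Y$.

For a vertex $\mathbf x=(x_0,\dots,x_k)$ of $L^k\Gamma$, define $F_{\mathbf x}:W^\ell\to V$ by
$$F_{\mathbf x}(\omega)=\varphi\big(x_0(a_0),\dots,x_k(a_k)\big).$$
Colour $\mathbf x$ by the orbit of $w_\ell(F_{\mathbf x})$, where $w_\ell$ acts coordinatewise on $V$.

Take an edge $\mathbf x\to\mathbf x'$, given by a walk $x_0\to\dots\to x_{k+1}$. Using the points $a_i$ of this longer walk, put
$$F'(\omega)=\varphi\big(x_1(a_1),\dots,x_{k+1}(a_{k+1})\big).$$
Then $F_{\mathbf x}(\omega)\to F'(\omega)$ for all $\omega$. Hence $w_\ell(F_{\mathbf x})\to w_\ell(F')$, and these two vertices lie in different orbits.

The definitions of $F'$ and $F_{\mathbf x'}$ differ in one respect only: wherever $F_{\mathbf x'}$ reads $e_{j_1,h}$, with $0\le h\le k$, the function $F'$ reads $e_{j_1,h+1}$. So $F_{\mathbf x'}=F''\circ\pi_{j_1}$ and $F'=F''\circ\pi'_{j_1}$ for a single function $F''$. By (4), $w_\ell(F')$ and $w_\ell(F_{\mathbf x'})$ lie in the same orbit.

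Thus $\mathbf x$ and $\mathbf x'$ have different colours. So $\chi(L^k\Gamma)\le m$, and (1) gives $\chi(\Gamma)\le M$. This contradicts Step 3. ∎
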